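# The Bethe–Sommerfeld conjecture holds in a circular tube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet Schrödinger operator with a smooth periodic potential in a straight three-dimensional tube of circular cross-section. We prove that its spectrum has finitely many gaps, for every period, radius and potential. A gap at high energy would force the right-moving and left-moving Bloch waves to match in pairs with superpolynomial accuracy. These pairs give integer points near a perturbed transcendental hypersurface, and we show that there are too few such points.

*Keywords:* Bethe–Sommerfeld conjecture, periodic waveguide, spectral gaps, determinant method, Ax–Schanuel theorem

## 1. Introduction

The Bethe–Sommerfeld conjecture [18] asserts that a Schrödinger operator periodic in two or more directions has finitely many spectral gaps. After work in low dimensions, see [8, 17], it was established for smooth potentials in all dimensions by Parnovski [15]; see also Veliev [20].

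Exner and Turek [9] examined the conjecture for quantum graphs, where the answer depends on Diophantine properties of the edge lengths. They singled out waveguides as a long-standing open case. A waveguide is periodic in one direction only, yet its dispersion curves cross. One of their two examples is the straight tube with a periodic potential, and we settle this problem for the circular tube.

Let $\mathbb D\subset\mathbb R^2$ be a disc and $\Omega=\mathbb R\times\mathbb D$, with points $(x,y)$. Let $V\in C^\infty(\overline\Omega)$ be real and $T$-periodic in $x$. Let $H=-\Delta+V$ in $L^2(\Omega)$, with the Dirichlet condition.

**Theorem 1.1.** *The spectrum of $H$ contains a half-line and has finitely many gaps.*

No symmetry or smallness of $V$ is assumed, and no period is excluded. We prove more, namely that the bands overlap.

**Theorem 1.2.** *There are $\kappa,\lambda_0>0$ such that, for every $\lambda\ge\lambda_0$, the interval $[\lambda-\lambda^{-\kappa},\lambda+\lambda^{-\kappa}]$ lies in a single spectral band of $H$.*

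The closest earlier results concern planar strips with a short period. Beeken [2] proved that the number of gaps is finite when the period is less than $1/8$ of the width, and Borisov [6] raised this ratio to about $0.202$. Their results allow bounded perturbations. We know of no earlier result for a general potential in a three-dimensional tube.

The known methods do not carry over. The proofs in [2, 6] follow [8]: the unperturbed counting function oscillates in the quasimomentum by more than a potential can compensate. In three dimensions the two effects are expected to have the same order, $\lambda^{1/2}$. The proofs in [15, 20] move along the isoenergetic surface to a point free of coincidences. In a tube this surface is a finite set.

Our starting point is the classical principle, due to Krein, that Floquet multipliers leave the unit circle by colliding with multipliers of the opposite type [21]. Section 2 reduces the problem to resonant clusters, as is usual in the subject [15, 20]. Section 3 shows that the slow modes cannot form an almost flat band, using Thomas's complex quasimomentum [19] and a subharmonicity argument in the spirit of Craig and Simon [7]. Section 4 derives a quantization condition of Keller–Rubinow and Lazutkin type [12, 14] for most other modes.

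Section 5 contains the arithmetic. It rests on Ax's theorem [1] and on the determinant method of Bombieri, Pila and Wilkie [5, 16]. Habegger [11] counted rational points near a fixed definable set, and zeros of Bessel functions of fixed order are studied by point counting in [3]. Our hypersurface varies with the energy and is only smooth, so we prove a separate counting lemma. As in Binyamini and Novikov [4], it uses division instead of parametrization. Section 6 completes the proof.

## 2. Reduction to resonant states

### 2.1. Floquet decomposition

By scaling, $\mathbb D$ is the unit disc. Write $y=r\mathbf e(\varphi)$ with $\mathbf e(\varphi)=(\cos\varphi,\sin\varphi)$, and put $\tau=2\pi/T$. The bands of $H$ are the ranges of the ordered eigenvalues $\lambda_p(k)$ of
$$H(k)=\xi^2-\Delta_y+V,\qquad \xi=-i\partial_x+k,$$
in $L^2((\mathbb R/T\mathbb Z)\times\mathbb D)$. Since $\min_k\lambda_p(k)\to\infty$, Theorem 1.2 implies Theorem 1.1.

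The normalized Dirichlet eigenfunctions of the disc are $\phi_{mj}\propto J_m(\rho_{mj}r)\mathrm e^{im\varphi}$, where $m\in\mathbb Z$, $j\ge1$, and $\rho_{mj}$ is the $j$-th positive zero of $J_m$. We have $\rho_{mj}>|m|$ and $\rho_{m,j+1}-\rho_{mj}>3$. Put
$$S(\rho,m)=\sqrt{\rho^2-m^2}-m\arccos(m/\rho),$$
so that $S(\rho,-m)=S(\rho,m)+\pi m$ and $0<\partial_\rho S\le1$. By [10, Theorem 1.4], for all $m$ and $j$,
$$0<S(\rho_{mj},|m|)-\pi\left(j-\tfrac14\right)<\rho_{mj}^2(\rho_{mj}^2-m^2)^{-3/2}.\tag{2.1}$$

Suppose that Theorem 1.2 fails. Then there are a sequence $\lambda=R^2\to\infty$ and numbers $0<\delta=O(R^{-\infty})$ such that no band contains $[\lambda-\delta,\lambda+\delta]$. Here $O(R^{-\infty})$ means $O(R^{-N})$ for every $N$. Consequently:

**(∗)** *The number of eigenvalues of $H(k)$ below $\lambda$ is the same for all $k$ with $\operatorname{dist}(\lambda,\sigma(H(k)))>\delta$.*

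All estimates below are for large $R$ in this sequence. The constants $C,c>0$ depend only on $V$ and $T$ unless stated otherwise.

We call $(m,j)$ a *channel* and $s=(n,m,j)$, $n\in\mathbb Z$, a *state*. The state $s$ lies in the *row* $m$, at the *site* $z_s=(n,m)$. The functions $\chi_s=T^{-1/2}\mathrm e^{i\tau nx}\phi_{mj}$ form an orthonormal basis. In it, $H(k)-V-\lambda$ is diagonal with entries
$$d_s(k)=\xi_s^2+\rho_{mj}^2-\lambda,\qquad \xi_s=\tau n+k .$$
Let $P_z$ project onto the states at the site $z$. Smoothness of $V$ in $(x,\varphi)$ gives
$$\|P_zVP_{z'}\|\le C_N(1+|z-z'|)^{-N}\quad\text{for every }N.\tag{2.2}$$

### 2.2. The effective matrix

We use three scales,
$$\ell=R^{a/10},\qquad \Xi=R^a,\qquad X=R^{1/10},$$
where $a\in(0,1/100]$ will be fixed in Proposition 3.1. Divide $I_0=[\tau/6,\tau/3]$ into closed intervals $I$ of equal length $|I|\asymp R^{-1/5}$.

Given $I$, call a state *resonant* if $|d_s(k)|\le\ell$ for some $k\in I$. There are $O(R^3)$ such states. Join two of them if $|z_s-z_{s'}|\le\ell$, and call the connected components *clusters*.

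Let $P$ project onto the resonant states and let $Q=1-P$. For $k\in I$, the operator $Q(H(k)-\lambda)Q$ has an inverse $\mathcal G$ on $\operatorname{ran}Q$, of norm at most $2/\ell$. On $\operatorname{ran}P$ define
$$E(k)=1-\mathcal GQV,\qquad M(k)=P(H(k)-\lambda)E(k).$$
The matrix $M$ is the Schur complement, and
$$(H(k)-\lambda)E=M,\qquad (H(k)-\lambda)^{-1}=\mathcal GQ+EM^{-1}E^*.$$
The numbers of negative eigenvalues of $H(k)-\lambda$ and $M(k)$ differ by that of $Q(H(k)-\lambda)Q$, which is constant on $I$. Hence (∗) gives:

**(∗∗)** *The number of negative eigenvalues of $M(k)$ is the same for all $k\in I$ with $\|M(k)^{-1}\|\le(10\delta)^{-1}$.*

Let $M_{\mathcal C}$ be the diagonal block of $M$ belonging to a cluster $\mathcal C$.

**Lemma 2.1.** *Let $k\in I$, let $u$ be a unit vector supported in $\mathcal C$, and let $\psi=E(k)u$. The following hold uniformly.*

1. *$\|\psi-u\|\le C/\ell$. The parts of $\psi$ and $\xi\psi$ on the sites at distance greater than $\ell$ from $\mathcal C$ are $O(R^{-\infty})$.*
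2. *$\|M-\bigoplus M_{\mathcal C}\|=O(R^{-\infty})$. In particular, $(H(k)-\lambda)\psi=M_{\mathcal C}u+O(R^{-\infty})$.*
3. *$\langle M_{\mathcal C}'(k)u,u\rangle=2\langle\xi\psi,\psi\rangle$.*

*Proof.* The norm $\|Y\|_N=\sum_{q\in\mathbb Z^2}(1+|q|)^N\sup_z\|P_{z+q}YP_z\|$ is submultiplicative, and $\|V\|_N<\infty$ by (2.2). For each $N$ and large $R$, the Neumann series for $\mathcal G$ converges in this norm and gives $\|\mathcal GQV\|_N\le C_N/\ell$. Since $\ell$ is a power of $R$, claims 1 and 2 follow.

For claim 3, differentiate $M=E^*(H(k)-\lambda)E$. The terms containing $E'$ vanish, because $E'$ has range in $\operatorname{ran}Q$ and $(H(k)-\lambda)E$ has range in $\operatorname{ran}P$. ∎

By Rellich's theorem, the eigenvalues of $M_{\mathcal C}(k)$ can be arranged into $\#\mathcal C$ analytic functions on $I$. We call them *branches*.

A cluster is *central* if it contains a state with $|n|\le\ell$. In any other cluster $n$ has constant sign, and Lemma 2.1 gives
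$$\operatorname{sgn}(n)\,M'_{\mathcal C}(k)\ge1.\tag{2.3}$$
Indeed, $\xi$ preserves $\operatorname{ran}P$, and the part of $\psi$ on which $\xi$ has the opposite sign is negligible.

## 3. Absence of almost flat bands

The central clusters have no evident direction of motion. This section shows that they cause no harm on most intervals.

**Proposition 3.1.** *If $a$ is small enough, at least half of the intervals $I$ are* admissible *in the following sense. Every branch $\nu$ satisfies either $|\nu|\ge1/(2X)$ on all of $I$, or $|\nu'|\ge c$ on all of $I$.*

### 3.1. Counting slow rows

Call the row $m$ *slow* if $|\rho_{mj}^2-\lambda|\le X$ for some $j$. This $j$ is unique. We call $(m,j)$ a slow channel and write $e_m=\rho_{mj}^2-\lambda$ and $\phi_m=\phi_{mj}$.

Let $q_m$ be the distance from $m$ to the nearest other slow row. A slow row is *linked* if $q_m\le\ell$. It is *active* if it is linked and $|e_m|\le5\tau^2\Xi^2$.

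**Lemma 3.2.** *For $1\le q\le\ell$ and $1\le Y\le X$, at most $Cq^3\sqrt Y$ slow rows have $q_m=q$ and $|e_m|\le Y$.*

*Proof.* Put $\alpha(t)=\arccos(t/R)$, and let $m<m'=m+q$ be slow rows. We first show that
$$\sin\alpha\ge 1/(2q)\quad\text{on }[m,m'].\tag{3.1}$$
By symmetry, only the case $m>R/2$ needs proof. Let $j,j'$ be the indices of the two slow channels. Comparing the radial quadratic forms gives
$$\rho_{m'j}^2\ge\rho_{mj}^2+m'^2-m^2>\lambda+X,\qquad \rho_{m'j}\le (m'/m)\rho_{mj}\le R+3q .$$
Thus $j'<j$, and $J_{m'}$ has two zeros in $[R-1,R+3q]$. The function $w=\sqrt rJ_{m'}(r)$ solves $w''+(1-(m'^2-\frac14)r^{-2})w=0$. Sturm's theorem therefore gives
$$1-\left(m'^2-\tfrac14\right)(R+3q)^{-2}\ge\pi^2/(16q^2).$$
As $q^3=o(R)$, this implies (3.1).

Put $\varsigma(t)=S(R,t)/\pi+\frac14$, so that $\varsigma'=-\alpha/\pi$ and $\varsigma''=(\pi R\sin\alpha)^{-1}$. By (2.1) and (3.1), both rows satisfy
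$$\operatorname{dist}(\varsigma(m),\mathbb Z)\le C(|e_m|+q^3)/R.\tag{3.2}$$
Subtracting, and using $q^3\le X$, we see that both satisfy
$$|q\alpha(m)/\pi-p|\le CX/R$$
for some integer $p\in[0,q]$.

Fix $p$. Since $|\alpha'|\ge1/R$, the last inequality confines $m$ to an interval of length at most $CX$. On this interval $F(t)=q\varsigma(t)+pt$ varies by $O(X^2/R)=o(1)$, and $F''\ge q/(\pi R)$. By (3.2), the rows being counted satisfy $|F(m)-F_0|\le Cq(Y+q^3)/R$ with one fixed integer $F_0$. By convexity they lie in two intervals of length at most $C\sqrt{Y+q^3}$. Summing over $p$ proves the lemma. ∎

In particular, there are at most $C\ell^4\Xi$ active rows.

### 3.2. Complex quasimomenta

Put $b=(10\|V\|_\infty+2)/\tau$ and $\langle e\rangle=1+|e|$. Consider the rectangle
$$\mathcal D=\{\tau/8<\operatorname{Re}k<3\tau/8,\ 0<\operatorname{Im}k<2b\}.$$

**Lemma 3.3.** *Let $h(k)=\xi^2+v(x)+e$ in $L^2(\mathbb R/T\mathbb Z)$, where $e$ and $v$ are real and $\|v\|_\infty\le\|V\|_\infty$.*

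1. *There is $k_e\in[\tau/8,3\tau/8]$ such that, for $k\in\overline{\mathcal D}\setminus\{k_e\}$, the inverse $h(k)^{-1}$ exists and is a sum of two operators. The first has Hilbert–Schmidt norm at most $C\langle e\rangle^{-1/2}$. The second has rank at most two and norm at most $C\langle e\rangle^{-1/2}|k-k_e|^{-1}$.*
2. *For $k\in I_0$, the eigenvalues $\mu(k)$ of $h(k)$ are simple, differ from each other by at least $c$, and satisfy $|\mu'(k)|\ge c$.*

*Proof.* If $e$ exceeds a large constant, claim 1 follows from the Neumann series, with no second term.

Otherwise write $-u''+(v+e)u=f$ as a system for $(u,\langle e\rangle^{-1/2}u')$. Its matrix is antisymmetric up to a bounded term. So its fundamental matrix $\mathcal T(x)$ is bounded on $[0,T]$, and it has determinant one. Impose quasiperiodicity with the factor $\mathrm e^{ikT}$. Variation of constants expresses $u$ through a Volterra operator and a rank-two operator, both carrying the factor $\langle e\rangle^{-1/2}$. The rank-two operator contains $(\mathcal T(T)-\mathrm e^{ikT})^{-1}$, and
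$$\det(\mathcal T(T)-\mathrm e^{ikT})=\mathrm e^{ikT}\left(2\cos kT-\operatorname{tr}\mathcal T(T)\right).$$
Let $k_e$ minimize the modulus of the last bracket on $[\tau/8,3\tau/8]$. The trace is real, $|\operatorname{Im}\cos kT|\ge c\operatorname{Im}k$ on $\overline{\mathcal D}$, and $\sin kT\ge c$ on the real side. Hence the bracket has modulus at least $c|k-k_e|$. This proves claim 1.

For $k\in[\tau/8,3\tau/8]$ the multipliers $\mathrm e^{\pm ikT}$ are distinct, so the eigenvalues are simple. Apply claim 1 with $e-\mu(k)$ in place of $e$. Then $k_e=k$, and so $|\mu(k')-\mu(k)|\ge c|k'-k|$. An energy determines at most one $k$ in this interval, so different eigenvalue functions have disjoint ranges on it. Since $I_0$ lies in its interior, claim 2 follows. ∎

Let $\mathcal M$ be the set of slow rows within distance $\ell$ of an active row. All of them are linked, and $\#\mathcal M\le C\ell^5\Xi=C\Xi^{3/2}$.

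Let $\Pi_m$ project onto $L^2(\mathbb R/T\mathbb Z)\otimes\phi_m$. Let $L(k)$ be the compression of $H(k)-\lambda$ to the sum of these spaces over $m\in\mathcal M$. Then
$$L(k)=\bigoplus_{m\in\mathcal M}h_m(k)+U .$$
Here $h_m$ is as in Lemma 3.3, with $e=e_m$. Moreover $\Pi_mU\Pi_m=0$, $\|U\|\le2\|V\|_\infty$ and, by (2.2),
$$\|U\Pi_m\|\le\epsilon_m:=Cq_m^{-5}.$$

**Lemma 3.4.** *If $a$ is small enough, then $\|L(k)^{-1}\|\le R^{1/20}$ on a subset of $I_0$ of measure at least $\frac34|I_0|$.*

*Proof.* Put $K=\sum_{m\in\mathcal M}\epsilon_m\langle e_m\rangle^{-1/2}$. The rows with $|e_m|\le\Xi^4$ contribute at most $C\sum_qq^{-2}\log\Xi$, by Lemma 3.2 and dyadic summation. The others contribute at most $C\Xi^{3/2}\Xi^{-2}$. Hence
$$1+K\le Ca\log R,\tag{3.3}$$
with $C$ independent of $a$.

Let $G=\bigoplus h_m^{-1}$, $B=UG$ and $f(k)=\det(1+B(k))$. The operator $B$ is of trace class. The function $f$ is meromorphic near $\overline{\mathcal D}$, and its only poles in $\overline{\mathcal D}$ are among the real points $k_m:=k_{e_m}$.

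Fix $k$. Choose an orthonormal basis $\{v\}$ of right singular vectors of the operators $h_m^{-1}$, with singular values $\sigma_v$. Then $\langle Bv,v\rangle=0$ and $\|Bv\|\le\epsilon_m\sigma_v$. For a unit vector $w$, apply Hadamard's inequality to the positive operator $(1+B)^*(1+B)+ww^*$. This gives
$$|f|^2\left(1+\|((1+B)^*)^{-1}w\|^2\right)\le\prod_v\left(1+\|Bv\|^2+|\langle w,v\rangle|^2\right).$$
Take logarithms and the supremum over $w$. By Lemma 3.3,
$$2\log|f|+\log\left(1+\|(1+B)^{-1}\|^2\right)\le1+\sum_m\left[2\log\left(1+\frac{C\epsilon_m^2}{\langle e_m\rangle|k-k_m|^2}\right)+\frac{C\epsilon_m^2}{\langle e_m\rangle}\right].\tag{3.4}$$
Since $\int_{\mathbb R}\log(1+t^2/u^2)\,du=2\pi|t|$, the right-hand side has integral at most $C(1+K)$ over $\partial\mathcal D$.

At $k_*=\tau/4+ib$ we have $|\operatorname{Im}(\tau n+k_*)^2|\ge\tau b/2$ for all $n$. Hence $\|B(k_*)\|\le\frac12$. As $\operatorname{tr}B=0$,
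$$\log|f(k_*)|\ge-\|B(k_*)\|_{\rm HS}^2\ge-CK .$$

By subharmonicity, $\log|f(k_*)|$ is at most the mean of $\log|f|$ against the harmonic measure of $\mathcal D$ at $k_*$. The boundary poles do not affect this, since $\log|k-k_m|$ equals its own Poisson integral. The harmonic measure has a bounded density, which is also bounded below on $I_0$. Integrating (3.4) and using (3.3), we obtain
$$\int_{I_0}\log\left(1+\|(1+B(k))^{-1}\|^2\right)dk\le Ca\log R .$$

Thus $\|(1+B)^{-1}\|\le R^{1/40}$ outside a set of measure $Ca$. By Lemma 3.3, $\|G\|\le R^{1/40}$ outside a set of measure $C\Xi^{3/2}R^{-1/40}=o(1)$. Finally, $L^{-1}=G(1+B)^{-1}$. ∎

### 3.3. Proof of Proposition 3.1

We first show that, for all but a fraction $o(1)$ of the intervals $I$,
$$\text{all states of central clusters have }|n|\le2\Xi.\tag{3.5}$$

Every resonant state with $|n|\le2\Xi$ lies in a slow channel with $|e_m|\le5\tau^2\Xi^2$. If (3.5) fails, there is a chain of at least $\Xi/(2\ell)$ distinct resonant states, consecutively joined, with $\Xi\le|n|\le2\Xi$ and $n$ of one sign. Two of them cannot share a row, because their values $d_s$ would differ by at least $c\Xi$. So they all lie in active rows.

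A given active row contains a resonant state with $\Xi\le|n|\le2\Xi$ for at most a fraction $C\ell/\Xi$ of the intervals, and then it contains at most two. The average number of such states in all active rows is therefore at most $C\ell^5$. By Markov's inequality, (3.5) fails for a fraction at most $C\ell^6/\Xi=o(1)$ of the intervals.

Fix $a$ as in Lemma 3.4. At least half of the intervals satisfy (3.5) and contain a point $k_0$ with $\|L(k_0)^{-1}\|\le R^{1/20}$. We show that these intervals are admissible.

By (2.3), it suffices to consider a branch $\nu$ of a central cluster $\mathcal C$. Suppose that $|\nu(k)|\le1/X$ at some $k\in I$. Let $u$ be the corresponding unit eigenvector and $\psi=E(k)u$. By Lemma 2.1,
$$\|(H(k)-\lambda)\psi\|\le2/X,\qquad\|\xi\psi\|\le C\Xi,$$
and $\psi$ is negligible for $|n|>3\Xi$. States with $|n|\le3\Xi$ outside the slow channels have $|d_s|\ge X/2$. Since $\|(H(k)-V-\lambda)\psi\|\le C$, the vector $\psi$ is within $C/X$ of its projection onto the slow channels at distance at most $\ell$ from $\mathcal C$. There are two cases.

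*The rows of $\mathcal C$ are linked.* They are then active. The projection $\tilde\psi=\sum_{m\in\mathcal M}\Pi_m\psi$ has norm $1+o(1)$ and satisfies
$$\|L(k_0)\tilde\psi\|\le C/X+C\Xi|I|\le CR^{-1/10}.$$
This contradicts the choice of $k_0$.

*The cluster lies in a single row $m$ that is not linked.* Then $\|\psi-\Pi_m\psi\|\le C/X$ and $\|h_m(k)\Pi_m\psi\|\le C/X$. By Lemma 3.3, $\psi$ is within $C/X$ of an eigenfunction $\tilde\psi$ of $h_m(k)$ with eigenvalue $\mu(k)=O(1/X)$. Also $\|\xi\tilde\psi\|\le C\Xi$. Hence
$$\nu'(k)=2\langle\xi\psi,\psi\rangle=\mu'(k)\|\tilde\psi\|^2+O(\Xi/X),$$
and so $|\nu'(k)|\ge c$.

We have shown that $|\nu(k)|\le1/X$ implies $|\nu'(k)|\ge c$. Moreover $|\nu'|\le C\Xi$ on $I$, so $\nu$ varies by less than $1/(2X)$ on $I$. The required alternative follows. ∎

## 4. The quantization condition

### 4.1. Regular states

For $\omega=(\omega_1,\omega_2)$ in the open unit disc, put
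$$\hat\rho=\sqrt{1-\omega_1^2},\qquad \alpha=\arccos(\omega_2/\hat\rho),\qquad \beta=\omega_1\sin\alpha/\hat\rho,\qquad \hat S(\omega)=S(\hat\rho,\omega_2).$$
Then $\hat S>0$ and $\nabla\hat S=-(\beta,\alpha)$, and $(\beta,\alpha)$ are smooth coordinates on the disc. For $q\in\mathbb Z^2$ put $\theta_q=\tau q_1\beta+q_2\alpha$. For $\eta>0$ let
$$\mathcal K_\eta=\{|\omega_1|\ge\eta,\ |\omega_2|\ge\eta,\ |\omega|^2\le1-\eta\}.$$

Fix small $\eta,\gamma>0$. A state $s$ is *regular* if $\rho_{mj}<R$ and the point
$$\omega_s=R^{-1}\left(\operatorname{sgn}(n)\sqrt{\lambda-\rho_{mj}^2},\,m\right)$$
lies in $\mathcal K_\eta$ and satisfies
$$|\sin\theta_q(\omega_s)|\ge2\gamma|q|^{-3}\qquad(0<|q|\le\ell).\tag{4.1}$$
Implied constants in statements about regular states may depend on $\eta$ and $\gamma$.

**Lemma 4.1.**

1. *For every $\varepsilon>0$ one can choose $\eta,\gamma$ so that the number of irregular resonant states, summed over all $I$, is at most $\varepsilon R^2$.*
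2. *A regular resonant state forms a cluster by itself.*

*Proof.* There are $O(R)$ channels with $|\rho_{mj}^2-\lambda|\le R$. Each has $O(\sqrt\ell)$ resonant states for each $I$, so together they contribute $o(R^2)$. A channel with $\rho_{mj}^2<\lambda-R$ contributes $O(1)$ to the whole sum, and the remaining channels contribute nothing. It therefore suffices to count the channels, taken with a sign, for which regularity fails.

Since consecutive Bessel zeros differ by more than $3$, at most $C\sqrt\eta R^2$ of them have $\omega_s\notin\mathcal K_\eta$. In $\mathcal K_\eta$ the points $\omega_s$ are $c_\eta/R$-separated. The $1/R$-neighbourhood of the part of $\mathcal K_\eta$ where (4.1) fails for a given $q$ has area at most $C_\eta(\gamma|q|^{-3}+|q|/R)$. Summing over $q$ gives at most $C_\eta(\gamma+\ell^3/R)R^2$ further channels. Choosing first $\eta$ and then $\gamma$ proves claim 1.

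Let $s$ be regular and resonant, and let $s'$ be resonant at the site $z_s+q$, with $|q|\le\ell$. On $I$ we have $d_s,d_{s'}=O(R^{4/5})$. Hence
$$\rho_{mj}=\sqrt{\lambda-\xi_s^2}+O(R^{-1/5}),$$
and likewise for $s'$. If $q=0$, this forces $s'=s$. Otherwise, (2.1) gives
$$R\hat S(\xi_s/R,m/R)+\pi/4\in\pi\mathbb Z+O(R^{-1/5}),$$
and the same holds for $s'$. Subtraction and Taylor's formula give $\sin\theta_q(\omega_s)=O(R^{-1/5})$, contrary to (4.1). ∎

### 4.2. Location of the crossings

**Proposition 4.2.** *There are smooth real functions $\sigma_R$ on a fixed neighbourhood of $\mathcal K_\eta$, which are $O(1/R)$ together with all their derivatives, with the following property. If $s$ is regular and resonant and $M_{\{s\}}(k)=0$, then $\omega=(\xi_s(k),m)/R$ satisfies*
$$R\hat S(\omega)+\sigma_R(\omega)+\pi/4\in\pi\mathbb Z+O(R^{-\infty}).\tag{4.2}$$

*Proof.* *Step 1: approximate solutions.* For $\omega$ near $\mathcal K_\eta$ with $m=R\omega_2\in\mathbb Z$, consider
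$$\Psi(x,y)=\mathrm e^{iR\omega_1x}\int_0^{2\pi}\mathrm e^{iR\hat\rho\,y\cdot\mathbf e(\vartheta)+im\vartheta}A(x,y,\vartheta)\,d\vartheta,\qquad A\sim\sum_{p\ge0}R^{-p}A_p .$$
Let $\mathcal X=\omega_1\partial_x+\hat\rho\,\mathbf e(\vartheta)\cdot\nabla_y$. We have $(-\Delta+V-\lambda)\Psi=O(R^{-\infty})$ if
$$\mathcal XA_0=0,\qquad 2i\mathcal XA_{p+1}=(V-\Delta)A_p .$$
Prescribe $A=f(x,\vartheta)$ on the plane $y\cdot\mathbf e(\vartheta)=0$, where $f$ is smooth and periodic in both variables. Each characteristic joins this plane to the boundary inside the tube. So the equations have unique smooth periodic solutions on $\overline\Omega$, and these depend smoothly on $\omega$.

At the boundary point $y=\mathbf e(\varphi)$, the phase has two nondegenerate critical points, $\vartheta=\varphi+\pi/2\mp\alpha$. Put $\Theta=R\hat S(\omega)-\pi/4$. Stationary phase gives
$$\Psi|_{r=1}=c_\omega R^{-1/2}\mathrm e^{iR\omega_1x+im\varphi}\left(\mathrm e^{i\Theta}\mathcal L_+f+\mathrm e^{-i\Theta}\mathcal L_-f\right)+O(R^{-\infty}),\tag{4.3}$$
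where $|c_\omega|\asymp1$. Here $\mathcal L_\pm\sim\sum R^{-p}\mathcal L_{\pm,p}$, the $\mathcal L_{\pm,p}$ are continuous operators on smooth periodic functions that depend smoothly on $\omega$, and
$$\mathcal L_{\pm,0}f=f(x\mp\beta,\ \varphi+\pi/2\mp\alpha).$$

*Step 2: choice of $f$.* We seek $f\sim1+\sum_{p\ge1}R^{-p}f_p$ and a scalar $\sigma\sim\sum_{p\ge1}R^{-p}\sigma_p(\omega)$ with $\mathcal L_+f=\mathrm e^{2i\sigma}\mathcal L_-f$. At order $p$ this reads
$$(\mathcal L_{+,0}-\mathcal L_{-,0})f_p=2i\sigma_p+g_p,$$
where $g_p$ is determined by the earlier terms. Choose $\sigma_p$ so that the right-hand side has mean zero.

The operator on the left multiplies the Fourier mode $q$ by $-2i^{1+q_2}\sin\theta_q$. Define $f_p$ by dividing each mode $q\ne0$ by this number and multiplying it by $\zeta(|q|^3\sin\theta_q/\gamma)$. Here $\zeta$ is smooth, vanishes near $0$ and equals $1$ outside $(-1,1)$. The resulting multiplier and its $\omega$-derivatives grow polynomially in $q$. So $f_p$ and $\sigma_p$ are smooth in all variables, including $\omega$, and they do not depend on $R$.

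Sum the series by Borel's lemma, and put $\sigma_R=\operatorname{Re}\sigma$. Suppose that $|\sin\theta_q(\omega)|\ge\gamma|q|^{-3}$ for $0<|q|\le\ell$. Then each equation holds up to modes with $|q|>\ell$, which are $O(R^{-\infty})$. The bracket in (4.3) becomes
$$2\mathrm e^{i\sigma}\cos(\Theta+\sigma)\,\mathcal L_-f+O(R^{-\infty}),\qquad \mathcal L_-f=1+O(1/R).\tag{4.4}$$

*Step 3: comparison with the Bloch wave.* Let $M_{\{s\}}(k)=0$. Since $M_{\{s\}}=d_s+O(1)$, we have $\omega=\omega_s+O(R^{-2})$. So (4.4) applies.

Write $\psi=\mathrm e^{ikx}E(k)\chi_s=\mathrm e^{ikx}\chi_s+w$. By Lemma 2.1, $(-\Delta+V-\lambda)\psi=O(R^{-\infty})$ and $\|w\|\le C/\ell$. The definition of $E$ gives $\|F\|\le C$ for $F=(-\Delta-\lambda)w$, and hence $\|\nabla w\|\le CR/\ell$. Rellich's identity on a period cell reads
$$\int_{r=1}|\partial_rw|^2=2\|\nabla_yw\|^2-2\operatorname{Re}\langle F,r\partial_rw+w\rangle .$$
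It shows that $\partial_rw=o(R)$ in $L^2$ of the boundary. The same identity shows that $\partial_r(\mathrm e^{ikx}\chi_s)$ equals $\mathrm e^{i\xi_sx+im\varphi}$ on the boundary, times a constant of size $\asymp R$.

The functions $\Psi$ and $\psi$ have the same quasimomentum, and $\psi$ vanishes at $r=1$. Green's formula therefore gives
$$\int_{r=1}\Psi\,\overline{\partial_r\psi}=O(R^{-\infty}).$$
With (4.3) and (4.4), this yields $\cos(\Theta+\sigma)=O(R^{-\infty})$, which implies (4.2). ∎

## 5. Number theoretic ingredients

The map $\omega\mapsto(u,w)=(\omega_2,\hat S(\omega)/\pi)$ is an analytic diffeomorphism of the half-disc $\omega_1>0$ onto its image. Write $\omega_1=g(u,w)$ for the first component of its inverse. For $u\ne0$,
$$g^2+\frac{u^2}{\cos^2\alpha}=1,\qquad \tan\alpha-\alpha=\frac{\pi w}{u}.\tag{5.1}$$

We use Ax's theorem [1] in the following form. If holomorphic germs $f_1,\dots,f_p$ of one variable are linearly independent over $\mathbb Q$ modulo constants, then the field $\mathbb C(f_1,\dots,f_p,\mathrm e^{f_1},\dots,\mathrm e^{f_p})$ has transcendence degree at least $p+1$ over $\mathbb C$.

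**Lemma 5.1.** *Let $(u_0,w_0)$ and $(u_0',w_0')$ lie in the domain of $g$, with $u_0u_0'\neq0$. Put*
$$\Phi(u,u',w',t)=g(u,w_0)+g(u',w')-\tau t,$$
*and let $z_0=(u_0,u_0',w_0',t_0)$ be a zero of $\Phi$. Near $z_0$, the complex zero set of $\Phi$ contains no germ of an algebraic surface and no germ of a line.*

*Proof.* Consider a germ of an irreducible algebraic curve in the zero set. Let $\mathbb F$ be its function field, which has transcendence degree one. Write $g,\alpha$ for the functions of $(u,w_0)$, and $g',\alpha'$ for those of $(u',w')$; primes do not denote derivatives here. We claim that $\alpha$ and $\alpha'$ are constant on the curve.

Suppose that $g$ or $\mathrm e^{i\alpha}$ is algebraic over $\mathbb F$. By (5.1), so are both $\mathrm e^{i\alpha}$ and $\alpha$, and Ax's theorem forces $\alpha$ to be constant. Conversely, if $\alpha$ is constant then $g$ is algebraic over $\mathbb F$. The same holds for the primed functions. Since $g+g'=\tau t$, if one angle is constant then so is the other.

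Suppose that neither is constant. By (5.1), the functions $\alpha,\alpha',\mathrm e^{i\alpha},\mathrm e^{i\alpha'}$ are algebraic over $\mathbb F(g)$, which has transcendence degree at most two. Ax's theorem gives $\alpha'=p\alpha+c_1$, with $p\in\mathbb Q\setminus\{0\}$ and $c_1\in\mathbb C$. Then
$$\tan(p\alpha+c_1)-p\tan\alpha=c_1+\pi(w'/u'-pw_0/u)\in\mathbb F .$$
The left-hand side is a rational function of a root of $\mathrm e^{i\alpha}$. It must be constant, since $\mathrm e^{i\alpha}$ is transcendental over $\mathbb F$. Differentiating in $\alpha$ gives $\cos^2\alpha'=\cos^2\alpha$. Hence, by (5.1),
$$1-(\tau t-g)^2=(1-g^2)u'^2/u^2 .$$
This polynomial equation for $g$ over $\mathbb F$ is nontrivial, because its linear coefficient is $2\tau t$ and $t_0>0$. So $g$ is algebraic over $\mathbb F$, a contradiction. The claim is proved.

Since $w_0>0$, it follows from (5.1) that $u$, $g$ and $w'/u'$ are constant on the curve, and that
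$$(\tau t-g)^2+u'^2/\cos^2\alpha'=1 .$$
The curve is thus a nondegenerate conic, and not a line.

An algebraic surface contains algebraic curves in every tangent direction at a smooth point. If it lay in the zero set, $\alpha$ and $\alpha'$ would be constant on it. It would then lie in one such conic, which is absurd. ∎

We also use the theorem of Bombieri and Pila [5]. An irreducible plane curve of degree $d$ has $O_{d,\varepsilon}(N^{1/d+\varepsilon})$ integer points in a square of side $N$, uniformly in its coefficients.

**Lemma 5.2.** *Let $\Phi$ be real analytic near $z_0\in\mathbb R^4$. Suppose that near $z_0$ its complex zero set contains no germ of an algebraic surface or of a line. Let smooth real functions $\Phi_R$ converge to $\Phi$ with all derivatives near $z_0$, along a sequence $R\to\infty$.*

*Let $\mathcal P_R\subset R^{-1}\mathbb Z^4$ be sets converging to $z_0$, of diameter at most $R^{-\varepsilon}$ for some fixed $\varepsilon>0$. Suppose that the points of $\mathcal P_R$ have distinct first coordinates, and that $\Phi_R=O(R^{-\infty})$ on $\mathcal P_R$. Then $\#\mathcal P_R<R^{3/5}$ for large $R$.*

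*Proof.* Suppose that $\#\mathcal P_R\ge R^{3/5}$ along a subsequence. Let $\mathcal I_R(D)$ be the space of real polynomials of degree at most $D$ that vanish on $\mathcal P_R$. By a diagonal argument we may assume, for each $D$, that its codimension is eventually a constant $r(D)$, and that it converges in the Grassmannian to a space $\mathcal I(D)$.

We prove the following for $p=4,3,2$:
$$\text{if }\ r(D)<\binom{D+p+1}{p+1}\ \text{ for some }D,\ \text{ then }\ r(D')=O(D'^{\,p-1})\ \text{ as }D'\to\infty.\tag{5.2}$$

*Step 1: division.* Let $Y$ be the complex zero set of $\mathcal I(D)$. If $p+1$ coordinates were algebraically independent on $Y$, no nonzero polynomial in them would belong to $\mathcal I(D)$. This would contradict the hypothesis of (5.2). So $\dim Y\le p$.

The function $\Phi$ vanishes identically on no local component of $Y$ of dimension two or more. Thus the germ of $Y\cap\{\Phi=0\}$ at $z_0$ has dimension at most $p-1$. Choose real linear forms $\pi_1,\dots,\pi_{p-1}$ in $\zeta=z-z_0$ that cut this germ down to $z_0$, and write $\boldsymbol\pi$ for their tuple. Let $P_1,P_2,\dots$ be a basis of $\mathcal I(D)$.

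By the analytic Nullstellensatz, the ideal generated by the $P_i$, by $\Phi$ and by the $\pi_i$ contains all monomials in $\zeta$ of some degree $n_0$. So every germ $F$ is the sum of a polynomial of degree less than $n_0$, an element of the ideal $(P_i,\Phi)$, and a term $\sum\pi_iF_i$. Apply this again to the $F_i$, and continue. For every $N$ we obtain
$$F=\sum_iA_iP_i+A\Phi+\sum_{|\mathbf b|<n_0,\ |\mathbf c|<N}\kappa_{\mathbf{bc}}\,\zeta^{\mathbf b}\boldsymbol\pi(\zeta)^{\mathbf c}+O(|\zeta|^N),\tag{5.3}$$
where $A_i$ and $A$ are polynomials of degree less than $N$.

Statement (5.3) says that a linear map between finite-dimensional spaces of jets is onto. Nearby maps are also onto, with uniformly bounded right inverses. So for large $R$, (5.3) remains valid with bounded coefficients after three replacements: $z_0$ by a point $z_R\in\mathcal P_R$, $\Phi$ by $\Phi_R$, and the $P_i$ by nearby elements of $\mathcal I_R(D)$.

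On $\mathcal P_R$, every monomial of degree at most $D'$ therefore has the form
$$z^{\mathbf a}=\sum\kappa_{\mathbf{abc}}\,\zeta^{\mathbf b}\boldsymbol\pi(\zeta)^{\mathbf c}+O(R^{-\varepsilon N}),\qquad \zeta=z-z_R,\tag{5.4}$$
with coefficients bounded independently of $R$.

*Step 2: the determinant.* Let $r=r(D')$. The matrix $(z^{\mathbf a})$, with $z\in\mathcal P_R$ and $|\mathbf a|\le D'$, has a nonzero minor of order $r$. Since $Rz\in\mathbb Z^4$, this minor has modulus at least $R^{-D'r}$.

Expand the minor using (5.4) and multilinearity. A term containing no remainder vanishes unless its $r$ pairs $(\mathbf b,\mathbf c)$ are distinct. There are only $O(t^{p-1})$ pairs with $|\mathbf c|<t$. So, for $r$ large, distinct pairs have $\sum|\mathbf c|\ge c_2r^{1+1/(p-1)}$, where $c_2>0$ depends only on $n_0$. The minor is therefore
$$O\left(R^{-c_2\varepsilon r^{1+1/(p-1)}}+R^{-\varepsilon N}\right).$$
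Take $N>D'r/\varepsilon$ and let $R\to\infty$. We obtain $c_2\varepsilon r^{1/(p-1)}\le D'$, which proves (5.2).

*Step 3: reduction to a line.* The hypothesis of (5.2) is trivial for $p=4$, and the conclusion for $p$ gives the hypothesis for $p-1$. Hence $r(D)=O(D)$. Fix $D$ with $r(D)<\binom{D+2}{2}$. For $i=2,3,4$, some nonzero polynomial in $(z_1,z_i)$ of degree at most $D$ vanishes on $\mathcal P_R$.

The projection of $\mathcal P_R$ to the $(z_1,z_i)$-plane is injective. By the Bombieri–Pila theorem, the nonlinear components of the curve carry only $o(R^{3/5})$ of the points. So a fixed proportion of the points project to one line, on which $z_1$ is not constant. Doing this successively for $i=2,3,4$, we find a fixed proportion of $\mathcal P_R$ on one line in $\mathbb R^4$.

These points are $1/R$-separated and their number tends to infinity. The divided differences of $\Phi_R$ at them, of any fixed order, are $O(R^{-\infty})$. Pass to a subsequence along which the lines converge. By the mean value theorem, all derivatives of $\Phi$ along the limit line vanish at $z_0$. Thus $\Phi$ vanishes on a germ of a line, a contradiction. ∎

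## 6. Number of spectral gaps

We now show that (∗) is impossible.

*Step 1: every interval contains many crossings.* Since $\partial_wg=-\pi/\beta$ is not constant in $w$, there is a closed rectangle in the domain of $g$ on which $u>0$ and $\partial_w^2g\ne0$. For $(m,j-\frac14)/R$ in this rectangle, (2.1) gives
$$\sqrt{\lambda-\rho_{mj}^2}=Rg\left(m/R,(j-\tfrac14)/R\right)+O(1/R).$$

For fixed $m$, the main term has second derivative of size $\asymp1/R$ in $j$. By van der Corput's second derivative test, its exponential sums of frequency $p$ are $O(\sqrt{pR})$. By the Erdős–Turán inequality, the number of its values in any interval modulo $\tau$ differs from the expected number by $O(R^{2/3})$; see [13] for both tools.

Since $R|I|\asymp R^{4/5}$, every $I$ has at least $c_0R^2|I|$ states with $n>0$ for which $d_s$ vanishes in the middle third of $I$. The constant $c_0>0$ does not depend on $\eta$ or $\gamma$.

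By Proposition 3.1 and Lemma 4.1, we can fix $\eta,\gamma$ and choose, for each $R$, an admissible $I$ with at most $\frac14c_0R^2|I|$ irregular resonant states. A regular state is a cluster by itself, with the single branch $d_s+O(1)$. So at least $\frac34c_0R^2|I|$ regular states have increasing branches that vanish in the middle half of $I$.

*Step 2: the crossings are paired.* By admissibility, each branch has at most one zero in $I$. Put
$$\delta_1=10\delta+\max_I\left\|M-\bigoplus M_{\mathcal C}\right\|=O(R^{-\infty}).$$
Let $Z$ consist of the zeros of all branches and the two endpoints of $I$.

If $\operatorname{dist}(k,Z)>C\delta_1$, then every branch has modulus at least $2\delta_1$ at $k$. In that case $\|M(k)^{-1}\|\le(10\delta)^{-1}$, and $M(k)$ has as many negative eigenvalues as there are negative branches. By (∗∗), this number is the same for all such $k$.

The components of the $C\delta_1$-neighbourhood of $Z$ have length $O(R^3\delta_1)=O(R^{-\infty})$. Each component that avoids the endpoints of $I$ must contain equally many zeros of increasing and of decreasing branches. We can therefore match the increasing branches of Step 1 injectively with decreasing branches, so that matched zeros are $O(R^{-\infty})$ apart.

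At most $\frac14c_0R^2|I|$ branches do not belong to regular states. This leaves at least $cR^{9/5}$ disjoint pairs of regular states
$$s=(n,m,j),\qquad s'=(n',m',j'),\qquad n>0>n',$$
whose zeros satisfy $k-k'=O(R^{-\infty})$.

*Step 3: the pairs give too many integer points.* For each pair put $\omega=(\xi_s(k),m)/R$ and $\omega'=(\xi_{s'}(k'),m')/R$. Then
$$\omega_1-\omega_1'=\tau(n-n')/R+O(R^{-\infty}).\tag{6.1}$$
Proposition 4.2 provides an integer $l=O(R)$ with
$$\hat S(\omega)+R^{-1}\left(\sigma_R(\omega)+\pi/4\right)=\pi l/R+O(R^{-\infty}),\tag{6.2}$$
and an integer $l'$ doing the same for $\omega'$. The numbers $m$ and $l$ determine $\xi_s(k)$ up to $O(1/R)$. Hence they determine $n$ and, by Lemma 4.1, the state $s$.

By the pigeonhole principle, at least $cR^{4/5}$ pairs share one value $l=l_R$. They have distinct values of $m$. Cover the range of the points
$$R^{-1}(m,\,m',\,l',\,n-n')$$
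by $O(R^{1/10})$ cubes of diameter $R^{-1/40}$. One cube contains a set $\mathcal P_R$ of at least $cR^{7/10}$ of these points.

Pass to a subsequence along which $l_R/R\to w_0$ and the cubes converge to a point $z_0=(u_0,u_0',w_0',t_0)$. By (6.2), the corresponding points $\omega$ and $\omega'$ converge to points of $\mathcal K_\eta$. In particular $u_0u_0'\ne0$. Near these two limits $\partial_1\hat S=-\beta\ne0$, so the implicit function theorem solves (6.2):
$$\omega_1=g_R^+(m/R,\,l_R/R)+O(R^{-\infty}),\qquad -\omega_1'=g_R^-(m'/R,\,l'/R)+O(R^{-\infty}).$$
Here $g_R^\pm\to g$ with all derivatives. By (6.1), the function
$$\Phi_R(u,u',w',t)=g_R^+(u,l_R/R)+g_R^-(u',w')-\tau t$$
is $O(R^{-\infty})$ on $\mathcal P_R$. It converges with all derivatives to the function $\Phi$ of Lemma 5.1. Lemma 5.2 now gives $\#\mathcal P_R<R^{3/5}$, whereas $\#\mathcal P_R\ge cR^{7/10}$.

This contradiction proves Theorem 1.2, and with it Theorem 1.1. ∎

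## 7. Concluding remarks

For the rectangular lattices of [9], the number of gaps depends on the arithmetic of the edge ratio. In the circular tube the period enters the pairing equation (6.1) only as the coefficient $\tau$, and Lemma 5.1 holds for every $\tau>0$. No period is exceptional because the action function of the disc is transcendental.

The proof of Lemma 5.2 uses compactness, so we obtain no explicit values of $\kappa$ and $\lambda_0$. Smoothness of $V$ is used to obtain superpolynomial accuracy, and we make no claim for merely bounded potentials.

The rotational symmetry of the cross-section is used in (2.2), in Lemma 3.2 and in Section 4. General cross-sections are not covered, and neither is the periodically curved tube, the other example raised in [9]. Lemma 5.2 does not depend on the geometry and may be useful for other integrable cross-sections.
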